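# Subspaces and quotients without local unconditional structure

Claude

*Autonomous unpublished manuscript*

**Abstract.** A separable Banach space all of whose subspaces and quotients have an unconditional basis is isomorphic to a Hilbert space. If the assumption is made on subspaces only, the space has cotype 2, it is Hilbertian whenever it has weak type 2, and its $n$-dimensional subspaces are within a power of $\log n$ of Euclidean space.

## Introduction

We prove the following characterization of Hilbert space: *a separable Banach space is isomorphic to a Hilbert space if and only if all its subspaces and all its quotients have an unconditional basis* (Theorem 3.2). For Banach lattices it is enough that they have local unconditional structure (l.u.st.).

This comes from a result on subspaces alone: a Banach lattice all of whose subspaces have l.u.st. has cotype 2 (Theorem 3.1). Such a lattice is Hilbertian as soon as it has weak type 2 (Theorem 4.1). Furthermore, in an arbitrary Banach space all of whose subspaces have l.u.st., the $n$-dimensional subspaces are at distance at most $C(\log n)^\theta$ from $\ell_2^n$ (Theorem 4.2).

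The background is the old question whether a space all of whose subspaces have an unconditional basis must be Hilbertian; see [C-K] and [A-C-K]. Such a space has type $2-\varepsilon$ and cotype $2+\varepsilon$ for every $\varepsilon>0$ [Sz]. It has weak cotype 2 by the method of Figiel and Johnson [F-J]; this is weaker than cotype 2 even for symmetric bases [C-N]. Komorowski and Tomczak-Jaegermann [K-T.1] showed that it is $\ell_2$-saturated, which is one half of the solution of the homogeneous space problem (see [G]). In [K-T.2] they obtained a Hilbert space under the assumption that all subspaces of $\ell_2(X)$, or of $\mathrm{Rad}(X)$, have l.u.st.

Our hypotheses involve $X$ only, and the results apply to $\ell_2$-saturated spaces such as the weak Hilbert spaces of [A-C-K]. The word "unconditional" cannot be omitted from the characterization: Johnson [J] gave a non-Hilbertian space in which every subspace of every quotient has a basis.

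Subspaces built from 2-dimensional pieces go back to [J-L-S], [Ke] and [B]. Section 1 contains a criterion of this kind which needs no unconditionality or complementation assumptions. In Section 2 it is applied to random biorthogonal systems, using intervals and selectors as in [K-T.1]. The outcome is that independent Gaussian vectors of large effective dimension add up as in a Hilbert space. In Section 3 we combine this with the idea from [F-J] of testing on large Euclidean sections of $\ell_1^n$. Section 4 gives the remaining applications.

We have not settled the original question, for subspaces alone. The case left over is described at the end of the paper.

## 1. Preliminaries and a criterion

Spaces are real and subspaces are closed. Unexplained terminology is that of [L-T] and [T.2].

A space $Y$ has l.u.st. if there is $C$ such that, for every finite-dimensional $E\subset Y$, the inclusion $E\to Y$ factors through a space with a 1-unconditional basis, with the product of the norms at most $C$. The infimum of such $C$ is $\operatorname{lust}(Y)$. Clearly $\operatorname{lust}(Y)\le\sup_E\operatorname{lust}(E)$, and $\operatorname{lust}(PY)\le\|P\|\operatorname{lust}(Y)$ for a projection $P$.

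The letter $H$ denotes a finite-dimensional Euclidean space with norm $|\cdot|$, and $g$ is a standard Gaussian vector in $H$. For $u:H\to X$ and $v:H\to X^*$ put
$$\ell(u)=(\mathbb E\|ug\|^2)^{1/2},\qquad \langle u,v\rangle=\mathbb E\,(vg)(ug).$$
For $u_r:H_r\to X$, the operator $\oplus u_r$ maps $(h_r)$ to $\sum u_rh_r$. We write $\operatorname{rad}(x_j)=(\mathbb E\|\sum\varepsilon_jx_j\|^2)^{1/2}$ for Rademacher averages. Both $\ell(\oplus u_r)$ and $\operatorname{rad}(x_j)$ are invariant under changes of sign, and do not increase when terms are deleted.

If $X$ does not contain $\ell_1^n$'s uniformly, then it is $K$-convex and of finite cotype ([P.1]; see also [T.2]). We use this in the following form.

**(K)** There is $\kappa\ge1$ such that for every $u\neq0$ there is $v$ with $\langle u,v\rangle=1$ and $\ell(v)\le\kappa/\ell(u)$.

**(G)** $X$ has cotype $q$ for some integer $q$, and Gaussian and Rademacher averages in $X$ are equivalent.

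**Lemma 1.1.** *Let $X$ be infinite-dimensional, and let all its subspaces have l.u.st. Then there is $\lambda$ such that $\operatorname{lust}(E)<\lambda$ for every finite-dimensional $E\subset X\oplus_2\ell_2$. Moreover, $X$ does not contain $\ell_1^n$'s uniformly.*

**Proof.** Suppose every finite-codimensional subspace of $X$ contains finite-dimensional subspaces with arbitrarily large l.u.st. constant. Mazur's construction then gives a subspace $Y$ with a Schauder decomposition $(E_n)$, of constant at most 2, such that $\operatorname{lust}(E_n)>n$. This contradicts $\operatorname{lust}(E_n)\le4\operatorname{lust}(Y)$. So the constants are bounded on some finite-codimensional $X_0\subset X$.

Let $F\subset X_0$ be finite-dimensional. Apply Dvoretzky's theorem in the kernel of a finite 2-norming set for $F$. It follows that $F\oplus_2\ell_2^n$ embeds in $X_0$ with a universal constant. Since $X\oplus_2\ell_2$ is isomorphic to $X_0\oplus_2\ell_2$, the first assertion follows.

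By [K-T.1, Theorem 3.1], $\ell_1$ has a subspace without l.u.st. Hence the l.u.st. constants of subspaces of the spaces $\ell_1^n$ are unbounded, and the second assertion follows. ∎

*In the rest of this section and in Section 2, $X$ is as in Lemma 1.1, and $\lambda,\kappa,q$ are as above.* Throughout the paper, $C$ denotes constants depending only on $X$.

**Lemma 1.2.** *For $u:H\to X$ and $k\ge1$ there is an orthogonal projection $P$ of rank less than $k$ such that $\|u(I-P)\|\le Ck^{-1/q}\ell(u)$.*

**Proof.** Assume $\dim H\ge k$. Choose a unit vector $h_j$ at which $u$ attains its norm on $\{h_1,\dots,h_{j-1}\}^\perp$. Then
$$k^{1/q}\|uh_k\|\le\Big(\sum_{j\le k}\|uh_j\|^q\Big)^{1/q}\le C\ell(u).$$
Let $P$ be the projection onto the span of $h_1,\dots,h_{k-1}$. ∎

If $E$ is finite-dimensional and $\operatorname{lust}(E)<\lambda$, there are $f_k\in E$ and $f_k^*\in E^*$ such that, for $x\in E$ and $x^*\in E^*$,
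$$x=\sum_kf_k^*(x)f_k,\qquad \sum_k|f_k^*(x)|\,|x^*(f_k)|\le\lambda\|x\|\,\|x^*\|.\tag{1.1}$$
Let $\xi_j\in E$, $\eta_j\in E^*$ and $u:H\to E$. Integrate the inequality over independent random $x$ and $x^*$. Khintchine's inequality gives
$$\sum_k\Big(\sum_jf_k^*(\xi_j)^2\Big)^{1/2}\Big(\sum_j\eta_j(f_k)^2\Big)^{1/2}\le2\lambda\operatorname{rad}(\xi_j)\operatorname{rad}(\eta_j),\tag{1.2}$$
$$\sum_k|u^*f_k^*|\Big(\sum_j\eta_j(f_k)^2\Big)^{1/2}\le2\lambda\,\ell(u)\operatorname{rad}(\eta_j).\tag{1.3}$$

**Proposition 1.3.** *Let $J$ be a finite set, and let $x_j,y_j\in X$ and $x_j^*,y_j^*\in X^*$ for $j\in J$. Assume that $x_i^*(y_j)=y_i^*(x_j)=0$ for all $i,j$, and that $x_i^*(x_j)=y_i^*(y_j)=0$ for $i\ne j$. Then there is a partition $J=J_1\cup J_2\cup J_3$ such that, for all $s,s'\in\mathbb R^J$,*

$$\text{(i)}\quad\sum_{j\in J_1}|s_js_j'\,x_j^*(x_j)|\le6\lambda\big(\operatorname{rad}(s_jy_j)+|s|\big)\operatorname{rad}(s'_jx_j^*),$$
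$$\text{(ii)}\quad\sum_{j\in J_2}|s_js_j'\,y_j^*(y_j)|\le6\lambda\big(\operatorname{rad}(s_jx_j)+|s|\big)\operatorname{rad}(s'_jy_j^*),$$
$$\text{(iii)}\quad\sum_{j\in J_3}|s_js_j'|\le6\lambda\big(\operatorname{rad}(s_jx_j)+\operatorname{rad}(s_jy_j)\big)|s'|.$$

**Proof.** An index with $x_j^*(x_j)=0$ can be put in $J_1$, and one with $y_j^*(y_j)=0$ in $J_2$. So assume there are no such indices.

Let $(e_j)$ be orthonormal in $\ell_2$, and let $E\subset X\oplus_2\ell_2$ be spanned by the linearly independent vectors $(x_j,e_j)$ and $(y_j,e_j)$. Take $f_k,f_k^*$ as in (1.1), and write
$$f_k=\sum_ja_{kj}(x_j,e_j)+b_{kj}(y_j,e_j),\qquad a'_{kj}=f_k^*(x_j,e_j),\qquad b'_{kj}=f_k^*(y_j,e_j).$$
Then $\sum_kb'_{kj}b_{kj}=1$ for every $j$.

All real numbers $a,b,a',b'$ satisfy
$$|b'b|\le|b'a|+|a'b|+|(a'-b')(a+b)|.$$
Indeed, if $|b|\le|a+b|$, use $|b'|\le|a'|+|a'-b'|$. Otherwise write $|b'b|\le|b'a|+|b'||a+b|$, and use the same bound in the last term.

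Consequently, for each $j$ one of the sums
$$\sum_k|b'_{kj}a_{kj}|,\qquad\sum_k|a'_{kj}b_{kj}|,\qquad\sum_k|(a'_{kj}-b'_{kj})(a_{kj}+b_{kj})|$$
is at least $1/3$. Put $j$ in $J_1$, $J_2$ or $J_3$ accordingly.

For (i), take $\xi_j=s_j(y_j,e_j)$ and $\eta_j=s_j'(x_j^*,0)$. Then $f_k^*(\xi_j)\eta_j(f_k)=s_js_j'x_j^*(x_j)\,b'_{kj}a_{kj}$, and (i) follows from the Cauchy–Schwarz inequality and (1.2). For (ii), take $\xi_j=s_j(x_j,e_j)$ and $\eta_j=s_j'(y_j^*,0)$. For (iii), take $\xi_j=s_j(x_j-y_j,0)$ and $\eta_j=s_j'(0,e_j)$. ∎

## 2. A general estimate for Gaussian vectors

All the applications rest on the following theorem. It requires no lattice structure.

**Theorem 2.1.** *Let all subspaces of $X$ have l.u.st. Then, for all operators $u_r:H_r\to X$, $r=1,\dots,m$,*
$$\ell(\oplus u_r)\le C\Big(\sum\ell(u_r)^2\Big)^{1/2}+C\sum r^2\|u_r\|,\tag{2.1}$$
$$\Big(\sum\ell(u_r)^2\Big)^{1/2}\le C\,\ell(\oplus u_r)+C\sum r^2\|u_r\|.\tag{2.2}$$

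The systems to which Proposition 1.3 will be applied come from the next lemma.

**Lemma 2.2.** *Let $u_i:H_i\to X$ and $v_i:H_i\to X^*$ for $i=1,\dots,n$. There are random vectors $x_i\in X$ and $x_i^*\in X^*$ such that*

*(a) $x_i^*(x_j)=0$ for $i\ne j$;*

*(b) $\mathbb E\operatorname{rad}(s_ix_i)^2\le\ell(\oplus s_iu_i)^2$ and $\mathbb E\operatorname{rad}(s_ix_i^*)^2\le\ell(\oplus s_iv_i)^2$ for all scalars $s_i$;*

*(c) $\mathbb E\,|x_i^*(x_i)-\langle u_i,v_i\rangle|\le2\sqrt i\,\|u_i\|\,\ell(v_i)$.*

**Proof.** Let $g_i,g_i'$ be independent standard Gaussian vectors in $H_i$. Once $x_j,x_j^*$ are defined for $j<i$, let $Q_i$ be the orthogonal projection onto
$$\{h\in H_i:\ x_j^*(u_ih)=(v_ih)(x_j)=0\ \text{ for } j<i\}.$$
This subspace has codimension at most $2(i-1)$. Put $x_i=u_iQ_ig_i$ and $x_i^*=v_iQ_ig_i$. Then (a) holds.

The vectors $Q_ig_i+(I-Q_i)g_i'$ are independent and standard Gaussian. Their conditional expectations given $g_1,\dots,g_n$ are $Q_ig_i$. So (b) follows from Jensen's inequality.

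Define $A$ on $H_i$ by $(Ah,h')=(v_ih')(u_ih)$. Then $\operatorname{tr}A=\langle u_i,v_i\rangle$ and
$$\|A\|_{HS}^2=\mathbb E|u_i^*v_ig_i|^2\le\|u_i\|^2\ell(v_i)^2.$$
Given $g_1,\dots,g_{i-1}$, the variable $x_i^*(x_i)$ has mean $\operatorname{tr}(Q_iA)$ and variance at most $2\|A\|_{HS}^2$. Also $|\operatorname{tr}((I-Q_i)A)|\le\sqrt{2(i-1)}\,\|A\|_{HS}$. This gives (c). ∎

**Proposition 2.3.** *Let $\varepsilon=1/(12\kappa)$. If $\ell(u_r)=1$ for $r=1,\dots,m$ and $\sum\sqrt r\,\|u_r\|\le\varepsilon$, then*
$$C^{-1}|c|\le\ell(\oplus c_ru_r)\le C|c|\qquad\text{for all }c\in\mathbb R^m.$$

**Proof.** The function $N(c)=\ell(\oplus c_ru_r)$ is a 1-unconditional norm on $\mathbb R^m$, in which the unit vectors are normalized. Put $\delta=1/(100\lambda\kappa)$. Both estimates use the same construction, which we describe first.

Suppose $\{1,\dots,m\}$ is split into consecutive intervals $I_1<\dots<I_p$, with $p\ge2$. Let $J=I_1\cup\dots\cup I_{p-1}$, and put $b(r)=b$ for $r\in I_{b-1}$. For $2\le b\le p$, let $z_b$ be supported by $I_b$ with $N(z_b)=1$, and put $w_b=\oplus_{r\in I_b}z_b(r)u_r$. Then
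$$\ell(w_b)=1,\qquad\|w_b\|\le\sum_{r\in I_b}\|u_r\|.$$
Let $v_r$ ($r\in J$) and $w_b'$ be $X^*$-valued operators, with the same domains as $u_r$ and $w_b$, such that $\ell(v_r)\le\kappa$ and $\ell(w_b')\le\kappa$.

Form a list as follows. For $b=2,\dots,p$ in turn, write down the pairs $(u_r,v_r)$ with $r\in I_{b-1}$, and then $|I_{b-1}|$ copies of $(w_b,w_b')$. Apply Lemma 2.2 to this list. For each $r\in J$ we get $x_r,x_r^*$ from $(u_r,v_r)$, and $y_r,y_r^*$ from a copy of $(w_{b(r)},w'_{b(r)})$.

The pair $(u_r,v_r)$ has position at most $2r$ in the list. The copies of $(w_b,w_b')$ have positions less than $2\min I_b$. So (c) gives
$$\sum_{r\in J}\mathbb E\,|x_r^*(x_r)-\langle u_r,v_r\rangle|\le3\kappa\varepsilon=\tfrac14,\tag{2.3}$$
$$\sum_{b=2}^p\ \max_{r\in I_{b-1}}\mathbb E\,|y_r^*(y_r)-\langle w_b,w_b'\rangle|\le3\kappa\varepsilon=\tfrac14.\tag{2.4}$$

Given $\alpha,\beta>0$, apply Proposition 1.3 to $\alpha x_r$, $\beta y_r$, $x_r^*/\alpha$, $y_r^*/\beta$. This yields a partition $J_1,J_2,J_3$ of $J$ for each outcome. We shall define a probability $\mu$ on $J$, and write $\mu(J_i)\preceq A$ if $\mu(J_i)$ is bounded by a random variable with expectation at most $A$. Three such bounds must add up to at least 1.

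The expectations of the right sides of (i)–(iii) are estimated by the Cauchy–Schwarz inequality and (b). We also use that $\ell(\oplus_rs_rw)=|s|\,\ell(w)$ for copies of a single operator $w$.

*The upper estimate.* For an interval $I$, let $U(I)$ be the maximum of $N(c)$ over vectors $c$ supported by $I$ with $|c|=1$. Adding one index to $I$ increases $U(I)$ by at most 1. Let $K=\delta^{-3}$. Choose the intervals successively so that $U(I_b)\le K+1$ for all $b$, and $U(I_b)\ge K$ for $b<p$. If $p=1$, we are done.

Otherwise, let $\rho$ be the maximum of $N(\sum_{b\ge2}t_bz_b)$ over all $z_b$ as above and all $t$ with $|t|=1$. Then $N(c)\le(K+1)(\rho+1)|c|$ for every $c$. We claim that $\rho<\delta^{-2}$. Suppose not, and fix $z_b$ and $t_b\ge0$ attaining $\rho$.

On each $I_{b-1}$ choose a nonnegative vector $(c_r)$ of Euclidean norm 1 whose $N$-norm is at least $K$. By (K), after changing signs and rescaling, there are $v_r$ and $w'_b$ such that
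$$\pi_r:=c_r\langle u_r,v_r\rangle\ge0,\qquad\sum_{r\in I_{b-1}}\pi_r=1,\qquad\ell(\oplus_{r\in I_{b-1}}v_r)\le\kappa/K,$$
$$\nu_b:=t_b\langle w_b,w_b'\rangle\ge0,\qquad\sum_b\nu_b=1,\qquad\ell(\oplus_bw'_b)\le\kappa/\rho.$$
Put $\mu(\{r\})=\nu_{b(r)}\pi_r$.

For each $b$, use (i) with $s_r=c_r$ and $s_r'=1$ on $I_{b-1}$, and zero elsewhere. Multiply by $\nu_b$ and add. By (2.3),
$$\mu(J_1)\preceq6\lambda(\beta+1)\frac{\kappa}{\alpha K}+\frac14.$$

Next select one index $r_b$ from each $I_{b-1}$. Use (ii) with $s_{r_b}=t_b$ and $s'_{r_b}=1$, and zero elsewhere. Here $N(s)\le\rho+1$, since all the $r_b$ except the first lie in distinct intervals among $I_2,\dots,I_p$. Average over the selections with the weights $\prod_b\pi_{r_b}$. By (2.4),
$$\mu(J_2)\preceq6\lambda\big(\alpha(\rho+1)+1\big)\frac{\kappa}{\beta\rho}+\frac14.$$

Finally, use (iii) for single indices, and average with respect to $\mu$. This gives
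$$\mu(J_3)\preceq6\lambda(\alpha+\beta).$$

For $\alpha=\delta^2$ and $\beta=\delta$, the three bounds add up to at most $42\lambda\kappa\delta+\frac12<1$. This contradiction proves the claim. Hence $N(c)\le M|c|$ with $M=4\delta^{-5}$.

*The lower estimate.* Let $L(I)$ be the maximum of $|c|$ over vectors $c$ supported by $I$ with $N(c)=1$. Again, adding one index increases it by at most 1. Now let $K=M\delta^{-3}$. Choose the intervals so that $L(I_b)\le K+1$ for all $b$, and $L(I_b)\ge K$ for $b<p$. We may assume $p\ge2$.

Let $1/\rho$ be the minimum of $N(\sum_{b\ge2}t_bz_b)$ over all $z_b$ as above and all $t$ with $|t|=1$. Then $|c|\le(K+1)(\rho+1)N(c)$ for every $c$. Suppose $\rho\ge\delta^{-2}$, and fix $z_b,t_b$ attaining the minimum.

On each $I_{b-1}$ choose a vector $(c_r)$ of Euclidean norm 1 whose $N$-norm is at most $1/K$. By (K), choose $v_r$ and $w_b'$ with $\ell$-norms at most $\kappa$ and $\langle u_r,v_r\rangle=\langle w_b,w_b'\rangle=1$. Put $\mu(\{r\})=t_{b(r)}^2c_r^2$.

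Use (i) for single indices, and average with respect to $\mu$. By (2.3),
$$\mu(J_1)\preceq6\lambda(\beta+1)\frac\kappa\alpha+\frac14.$$

For each $b$, use (ii) with $s_r=s_r'=c_r$ on $I_{b-1}$, and zero elsewhere. Multiply by $t_b^2$ and add. By (2.4),
$$\mu(J_2)\preceq6\lambda\Big(\frac\alpha K+1\Big)\frac\kappa\beta+\frac14.$$

Finally, use (iii) with $s_r=s_r'=t_{b(r)}c_r$. We have $\ell(\oplus_rs_rw_{b(r)})=\ell(\oplus_bt_bw_b)=1/\rho$. The normalizations of the operators $\oplus_{r\in I_{b-1}}c_ru_r$ again satisfy the hypothesis of the proposition. So the upper estimate, already proved, gives $N(s)\le M/K$. Thus
$$\mu(J_3)\preceq6\lambda\Big(\frac{\alpha M}K+\frac\beta\rho\Big).$$

For $\alpha=\delta^{-2}$ and $\beta=\delta^{-1}$, the three bounds add up to at most $36\lambda\kappa\delta+\frac12<1$. Hence $\rho<\delta^{-2}$, and the lower estimate follows. ∎

**Proof of Theorem 2.1.** Consider the indices $r$ for which $u_r\neq0$ and $3r^2\|u_r\|\le\varepsilon\ell(u_r)$. Since $\sum r^{-3/2}<3$, Proposition 2.3 applies to the corresponding operators $u_r/\ell(u_r)$. Every other index satisfies $\ell(u_r)\le3\varepsilon^{-1}r^2\|u_r\|$. The triangle inequality now gives (2.1) and (2.2). ∎

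## 3. Lattices and spaces with an unconditional basis

A space with an unconditional basis is a Banach lattice after renorming. So the results of this section apply to such spaces.

**Theorem 3.1.** *A Banach lattice all of whose subspaces have l.u.st. has cotype 2.*

**Proof.** We may assume that the lattice $X$ is infinite-dimensional. It has finite cotype, so it is order continuous. Hence any finite set in $X$ can be approximated from the span $F$ of finitely many disjoint positive vectors $e_1,\dots,e_n$ (see [L-T, 1.b]).

By Khintchine's inequality, it suffices to show that nonnegative vectors $x_k=\sum_ix_k(i)e_i$ satisfy
$$S:=\Big(\sum_k\|x_k\|^2\Big)^{1/2}\le C\|x\|,\qquad\text{where }x=\Big(\sum_kx_k^2\Big)^{1/2}.$$
Discard the coordinates at which $x$ vanishes and rescale the others. We may then assume that $x=\sum e_i$, that is, $\sum_kx_k(i)^2=1$ for every $i$.

Choose nonnegative $x_k^*\in F^*$ with $\sum\|x_k^*\|^2=1$ and $\sum x_k^*(x_k)=S$. Put
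$$m_i=\sum_kx_k(i)\,x_k^*(e_i),$$
so that $\sum m_i=S$. Order the coordinates so that $m_i$ is nonincreasing.

Let $B_r=\{i:2^{r-1}\le i<2^r\}$ and $n_r=2^{r-1}$. Consider only those $r$ for which $B_r\subset\{1,\dots,n\}$, and put $m(r)=\min_{i\in B_r}m_i$. By monotonicity,
$$S\le3\sum_rn_r\,m(r).\tag{3.1}$$

Let $u:\ell_2^n\to F$ be the formal identity. By (G), $\ell(u)\le C\|x\|$. By Kashin's theorem (see [P.2, Chapter 6]), there are a universal $c_0>0$ and a subspace of $\ell_2(B_r)$, of dimension at least $n_r/2$, on which
$$\sum_{i\in B_r}|h(i)|\ge c_0\sqrt{n_r}\,|h|.\tag{3.2}$$
Intersect it with the kernel of the projection given by Lemma 1.2 for $u|_{\ell_2(B_r)}$ and $k=\lceil n_r/4\rceil$. We get a subspace $H_r$, with $\dim H_r\ge n_r/4$, such that $u_r=u|_{H_r}$ satisfies
$$\|u_r\|\le C2^{-r/q}\|x\|.$$

Put $a_r^2=\ell(u_r)^2+2^{-r/q}\|x\|^2$. From (2.2), and from (2.1) with the Cauchy–Schwarz inequality, we obtain
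$$\sum_ra_r^2\le C\|x\|^2,\qquad\ell(\oplus c_ru_r)^2\le C\sum_rc_r^2a_r^2\quad\text{for all scalars }c_r.\tag{3.3}$$

Let $E=u(\oplus H_r)$, and take $f_l,f_l^*$ for $E$ as in (1.1). Identify both $E$ and $E^*$ with $\oplus H_r$, and let $f_{l,r},f^*_{l,r}\in H_r$ be the components. Computing the trace of the projection onto $H_r$, we get
$$\sum_l|f^*_{l,r}|\,|f_{l,r}|\ge\dim H_r\ge n_r/4.\tag{3.4}$$

Put $c_{k,r}^2=n_r^{-1}\sum_{i\in B_r}x_k(i)^2$, so that $\sum_kc_{k,r}^2=1$. For fixed $k$, apply (1.3) to the operator $\oplus_rc_{k,r}u_r$ and the functionals $\eta_i(y)=x_k^*(e_i)\,y(i)$. Every signed sum of the $\eta_i$ has norm at most $\|x_k^*\|$. Hence
$$\sum_l\Big(\sum_r\sum_{i\in B_r}\frac{x_k(i)^2|f^*_{l,r}|^2}{n_r}\Big)^{1/2}\Big(\sum_ix_k^*(e_i)^2f_l(i)^2\Big)^{1/2}\le2\lambda\|x_k^*\|\,\ell(\oplus_rc_{k,r}u_r).$$

Sum over $k$. By (3.3), the right sides add up to at most $C\|x\|$. By the Cauchy–Schwarz inequality, (3.2) and (3.4), the left sides add up to at least
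$$\sum_l\sum_r\frac{|f^*_{l,r}|}{\sqrt{n_r}}\sum_{i\in B_r}m_i|f_l(i)|\ \ge\ c_0\sum_rm(r)\sum_l|f^*_{l,r}|\,|f_{l,r}|\ \ge\ \frac{c_0}4\sum_rn_r\,m(r).$$
By (3.1), $S\le C\|x\|$. ∎

**Theorem 3.2.** *A Banach lattice all of whose subspaces and quotients have l.u.st. is isomorphic to a Hilbert space. In particular, a separable Banach space is isomorphic to a Hilbert space if and only if all its subspaces and all its quotients have an unconditional basis.*

**Proof.** Assume that the lattice $X$ is infinite-dimensional. By Lemma 1.1 it contains neither $c_0$ nor $\ell_1$, so it is reflexive [L-T, 1.c.5]. Every subspace of $X^*$ is then the dual of a quotient of $X$, and l.u.st. passes to duals [F-J-T].

By Theorem 3.1, both $X$ and $X^*$ have cotype 2. Since $X$ is $K$-convex, it also has type 2. A space of type 2 and cotype 2 is Hilbertian by Kwapień's theorem [Kw].

A space as in the second statement has an unconditional basis itself, so the first statement applies to it. The converse is clear. ∎

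## 4. Further applications

Kwapień's theorem and Theorem 3.1 answer the question on subspaces for spaces of type 2. A weaker assumption suffices.

**Theorem 4.1.** *Let $X$ be a Banach lattice all of whose subspaces have l.u.st. Assume there is $M$ such that $\|\sum_{i\le n}x_i\|\le M\sqrt n$ for all disjoint vectors $x_1,\dots,x_n$ of norm at most 1. Then $X$ is isomorphic to a Hilbert space.*

The assumption holds in lattices of weak type 2 [C-N, Proposition 1.8]. Thus *a weak Hilbert space all of whose subspaces have an unconditional basis is Hilbertian.*

**Proof.** Let $x_1,\dots,x_n$ be disjoint, with norms $a_1\ge a_2\ge\dots$. Let $B_r=\{i\le n:2^{r-1}\le i<2^r\}$, and let $u_r:\ell_2(B_r)\to X$ send the unit vectors to the $x_i$. By (G),
$$\ell(u_r)\le CM2^{r/2}a_{2^{r-1}}.$$
If $(h_j^*)$ is the decreasing rearrangement of the moduli of the coordinates of $h$, summation by parts gives
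$$\|u_rh\|\le Ma_{2^{r-1}}\sum_j\frac{h_j^*}{\sqrt j}\le Ma_{2^{r-1}}\sqrt r\,|h|.$$

We have $\sum_r2^ra_{2^{r-1}}^2\le6\sum a_i^2$. So (2.1) yields $\|\sum x_i\|\le CM(\sum a_i^2)^{1/2}$. The reverse inequality holds, up to a constant, by Theorem 3.1. Thus spans of disjoint vectors are uniformly Euclidean. By approximation, so are all finite-dimensional subspaces of $X$. ∎

The next result holds for arbitrary Banach spaces.

**Theorem 4.2.** *If all subspaces of $X$ have l.u.st., there are $C$ and $\theta$ such that*
$$d(E,\ell_2^n)\le C(\log n)^\theta$$
*for every $E\subset X$ of dimension $n\ge2$.*

**Proof.** For $u:\ell_2^N\to X$ write $\sigma(u)=(\sum\|ue_i\|^2)^{1/2}$. Let $\tau_n$ and $\gamma_n$ be the best constants in
$$\gamma_n^{-1}\sigma(u)\le\ell(u)\le\tau_n\sigma(u)\qquad\text{for }u:\ell_2^n\to X.$$
We first show that, for any $N$, any $u:\ell_2^N\to X$ and any orthogonal projection $P$ of rank at most $n$,
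$$\sigma(uP)\le2\gamma_n\ell(u),\qquad\ell(uP)\le2\kappa\tau_n\sigma(u).\tag{4.1}$$

By [T.1], the 2-summing norm of an operator of rank at most $n$ is at most twice its 2-summing norm computed on $n$ vectors. This gives the first inequality. By duality, the Gaussian cotype 2 constant of $X^*$ on $n$ vectors is at most $\tau_n$. So the same argument gives $\sigma(vP)\le2\tau_n\ell(v)$ for $v:\ell_2^N\to X^*$. Choosing $v$ for $uP$ by (K), we get
$$1=\langle u,vP\rangle\le\sigma(u)\,\sigma(vP)\le2\kappa\tau_n\sigma(u)/\ell(uP).$$
This proves (4.1).

Now let $p=3q+1$ and $n=m^p$, and let $u:\ell_2^{nm}\to X$. Write $u=\oplus_{r\le m}u_r$, with each $u_r$ defined on $\ell_2^n$. By Lemma 1.2 there are projections $P_r$, of rank less than $m^{3q}$, such that $u_r'=u_r(I-P_r)$ satisfies $\|u_r'\|\le Cm^{-3}\ell(u_r)$. Then $P=\oplus P_r$ has rank at most $n$, and
$$\sum_rr^2\|u_r'\|\le C\max_r\ell(u_r).$$
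By (4.1) and Theorem 2.1,
$$\ell(u)\le\ell(uP)+C\Big(\sum\ell(u_r)^2\Big)^{1/2}\le C\tau_n\sigma(u),$$
$$\sigma(u)\le\sigma(uP)+\gamma_n\Big(\sum\ell(u_r')^2\Big)^{1/2}\le C\gamma_n\ell(u).$$

Thus $\tau_{m^{p+1}}\le C\tau_{m^p}$ for every $m$, and likewise for $\gamma$. So, at the cost of a factor $C$, a large index $N$ can be replaced by one not exceeding $N^{1-1/(2p+2)}$. After $O(\log\log N)$ such steps the index is bounded. Hence $\tau_N$ and $\gamma_N$ grow at most like a power of $\log N$.

Finally, let $\dim E=n$. Apply (4.1) to operators into $E$, with $P$ the projection onto $(\ker u)^\perp$. The Gaussian type 2 and cotype 2 constants of $E$ are then at most $2\kappa\tau_n$ and $2\gamma_n$. By Kwapień's theorem, their product bounds $d(E,\ell_2^n)$. ∎

**Remarks.**

**1.** Theorem 2.1 contains the result of [K-T.2] that $X$ is Hilbertian if all subspaces of $\ell_2(X)$ have l.u.st. Given $x_r\in X$, define $u_r:\ell_2^n\to\ell_2(X)$ by $u_rh=n^{-1/2}(h_ix_r)_{i\le n}$. Then $\ell(u_r)=\|x_r\|$ and $\|u_r\|=n^{-1/2}\|x_r\|$, while $\ell(\oplus u_r)$ is the Gaussian average of the $x_r$. Letting $n\to\infty$ shows that $X$ has type 2 and cotype 2.

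**2.** Suppose $X$ is not Hilbertian and all its subspaces have an unconditional basis. Then $X$ has cotype 2, its Euclidean distances grow at most like a power of $\log n$, and the ratios $n^{-1/2}\|\sum_{i\le n}x_i\|$ are unbounded over normalized disjoint blocks. Orlicz sequence spaces such as the one given by $t^2\log(1/t)$ near $0$ have all three properties. We do not decide whether such spaces contain a subspace without an unconditional basis. We also leave open whether the lattice assumption can be removed from Theorem 3.1.
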